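\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defini}[theorem]{Definition}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Poisson statistics for L\'evy matrices]
{Poisson statistics and complete localization for L\'evy matrices beyond the mobility edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A L\'evy matrix is a symmetric random matrix with independent $\alpha$-stable entries.
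For $0<\alpha<1$ it is predicted to have a mobility edge, given by an explicit equation $\lambda(E)=1$.
We prove that at every energy with $\lambda(E)<1$ the rescaled eigenvalues converge to a Poisson process,
and the eigenvectors are concentrated on a bounded number of coordinates.
\end{abstract}

\maketitle

\section{Introduction}

A real symmetric $N\times N$ matrix is called a L\'evy matrix if its entries on and above the diagonal are
independent, symmetric $\alpha$-stable random variables, multiplied by $N^{-1/\alpha}$.
A typical row has a bounded number of entries of order one. Such a matrix is therefore a hopping operator on a
sparse weighted graph, and near a given index it resembles an operator on a random tree.
A `mobility edge' is an energy which separates localized from extended eigenvectors.
By `complete localization' we mean that an eigenvector has nearly all of its $\ell^2$ mass on a number of
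coordinates which does not grow with $N$.

L\'evy matrices were introduced by Cizeau and Bouchaud \cite{CB} as a solvable model for the Anderson transition.
Their prediction, as revised by Tarquini, Biroli and Tarzia \cite{TBT}, says the following for $0<\alpha<1$.
There is a mobility edge, determined by an explicit equation $\lambda(E)=1$. Where $\lambda(E)>1$, the
eigenvectors are extended and the eigenvalues have GOE statistics. Where $\lambda(E)<1$, the eigenvectors are
completely localized and the eigenvalues have Poisson statistics.
In this article we prove the second half of this prediction.

The limiting spectral measure is well understood \cite{BAG,BDG,BCC}. On the extended side, Bordenave and Guionnet
proved delocalization estimates \cite{BG1,BG2}. Aggarwal, Lopatto and Yau \cite{ALY} obtained GOE statistics for
$1<\alpha<2$ at non-zero energies, and for almost every $\alpha<1$ at small non-zero energies.

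Less is known on the localized side. The extreme eigenvalues, of size $N^{1/\alpha}$, come from the largest
entries and have Poisson statistics \cite{Sos,ABP}. At energies of order one, localization has been established in
an averaged sense: the spectral weight of a short interval is distributed unevenly over the coordinates.
Bordenave and Guionnet \cite{BG1} proved this for $\alpha<2/3$ and large energies, with intervals whose length is
a small negative power of $N$. Aggarwal, Bordenave and Lopatto \cite{ABL} proved it on the unbounded components
of $\{\lambda<1\}$, with intervals that shrink after the limit $N\to\infty$ has been taken. They also proved
delocalization in the averaged sense where $\lambda>1$.
These results leave open whether an individual eigenvector lives on boundedly many coordinates or on a power of
$N$, and they do not reach the scale $1/N$ of the eigenvalue spacing. To our knowledge, neither Poisson statistics
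nor complete localization was known at any fixed energy, for any $\alpha$.

Poisson statistics are known for the Anderson model in regimes of localization \cite{Mol,Min}, including parts of
the spectrum on regular graphs \cite{Gei}, and at the spectral edge of sparse Erd\H{o}s--R\'enyi graphs \cite{ADK}.
More recently, mobility edges were established on Bethe lattices of large degree \cite{AL} and, in the averaged
sense, on random regular graphs \cite{LL}. The usual route to Poisson statistics divides the system into many
independent pieces and applies Minami's estimate. A L\'evy matrix has no such pieces. Also, its diagonal tends to
zero, so it supplies no random potential of order one to average over.

We follow instead the scheme which Sadel \cite{Sad} used for tree-strips of finite cone type, extending work of
Klein \cite{Kl} and of Klein and Sadel \cite{KS}. There, the exponential moments of the Green's function satisfy a
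fixed point equation which remains meaningful at real energies. A solution which is isolated on the real axis is
identified with the Green's function by continuity from the upper half plane. The spectrum of the linearized
equation is read off from finite matrices, one for each degree of homogeneity.
We apply this scheme to the finite matrix, with $(N\im z)^{-1}$ as the small parameter in place of the disorder.
The relevant finite matrix has size two and top eigenvalue close to $\lambda(E)$.

Several other ingredients come from earlier work. Locating the transition by linear stability goes back to
\cite{AAT}, and fractional moments go back to \cite{AM}. The reduction to a $2\times2$ matrix was found for the
limiting tree in \cite{TBT,ABL}. Gaussian representations of stable quadratic forms were used in \cite{BG1}.
What is new here is a contraction estimate for the finite matrix which holds down to $\im z=N^{-1+\ve}$, and a way
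to pass from this scale to individual eigenvalues.

\vspace{.2cm}

We now give the definitions. Fix $0<\alpha<1$ and put $\beta=\alpha/2$ and $\kappa=\Gamma(1-\beta)$.
Let $X$ be a real random variable with
\begin{equation}\label{eq-X}
\E e^{itX}=e^{-c_\alpha|t|^\alpha}\;,\qquad c_\alpha=\frac{\pi}{2\Gamma(\alpha)\sin(\pi\beta)}\;.
\end{equation}
With this normalization $\PP(|X|>t)\sim t^{-\alpha}$. Let $H$ be the symmetric $N\times N$ matrix whose entries
$H_{jk}$, $j\le k$, are independent copies of $N^{-1/\alpha}X$. Its eigenvalues are denoted by $\mu_k$ and its
real normalized eigenvectors by $\psi_k$.

Let $\HH$ be the open upper half plane. All powers are principal branches. For $z\in\overline\HH$, $\re y>0$ and
$0<p\le1$ define
\begin{equation}\label{eq-phi}
\varphi_p(z,y):=\frac1{\Gamma(p)}\int_0^\infty t^{p-1}e^{itz-\kappa t^\beta y}\,dt\;.
\end{equation}
We use the following facts from \cite{BAG,BDG,BCC}, see also \cite{BG1,ALY}. For $z\in\HH$, the entry
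$(H-z)^{-1}_{11}$ converges in law to a random variable $R(z)$. The analytic function $y(z):=\E(-iR(z))^\beta$
satisfies
\begin{equation}\label{eq-fp}
y(z)=\varphi_\beta(z,y(z))\;,
\end{equation}
and $i\varphi_1(z,y(z))$ is the Stieltjes transform of the limiting spectral measure.
The function $y$ extends continuously to $\RR$ (cf.\ Proposition~\ref{main1}), and for $E\in\RR$ we set
\begin{equation}
\rho(E):=\frac1\pi\re\varphi_1(E,y(E))\;,\qquad \ell(E):=\frac{\Gamma(\alpha)}{\pi}\,\varphi_\alpha(E,y(E))\;.
\end{equation}
Thus $\rho$ is the limiting density of states. With $a_1:=\beta\,\Gamma(\frac{1-\alpha}2)^2$ define
\begin{equation}\label{eq-lambda}
\lambda(E):=a_1\left(\sin(\pi\beta)\re\ell(E)+\sqrt{(\re\ell(E))^2+\cos^2(\pi\beta)(\im\ell(E))^2}\right),
\end{equation}
and let $I_\alpha:=\{E\in\RR:\lambda(E)<1\}$. The equation $\lambda(E)=1$ is equivalent to
\[
a_1^2\,(\sin^2(\pi\beta)-1)\,|\ell(E)|^2-2a_1\sin(\pi\beta)\re\ell(E)+1=0\;,
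\]
which is the mobility edge equation of \cite{TBT,ABL}. Finally, for a unit vector $\psi$ let
\[
\mathsf t_\delta(\psi):=\sum_j\psi(j)^2\,\one\{\psi(j)^2<\delta\}
\]
be the mass on its small coordinates. The remaining mass sits on at most $1/\delta$ coordinates.

\begin{theorem}\label{main}
Let $0<\alpha<1$ and $E_*\in I_\alpha$, and let $E=E(N)$ converge to $E_*$.
\begin{enumerate}[{\rm (i)}]
\item The point process $\Pi:=\sum_k\delta_{N(\mu_k-E)}$ converges in distribution, for the vague topology, to
the Poisson process of intensity $\rho(E_*)$.
\item For every $K>0$,
\[
\lim_{\delta\downarrow0}\;\limsup_{N\to\infty}\;\E\sum_{k:\,|\mu_k-E|\le K/N}\mathsf t_\delta(\psi_k)=0\;.
\]
\item For every compact set $I\subset I_\alpha$,
\[
\lim_{\delta\downarrow0}\;\limsup_{N\to\infty}\;\frac1N\,\E\sum_{k:\,\mu_k\in I}\mathsf t_\delta(\psi_k)=0\;.
\]
\end{enumerate}
\end{theorem}

The next statement shows that the theorem has content for every $\alpha$. It is essentially known
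\cite{BDG,ABL}. We include a proof because we need the facts established along the way.

\begin{prop}\label{main1}
The function $y$ extends continuously to $\overline\HH$, with $\re y>0$. The density $\rho$ is continuous and
positive. The set $I_\alpha$ is open and contains all energies of sufficiently large modulus.
\end{prop}

\begin{remark}
\noindent\begin{enumerate}[{\rm (i)}]
\item By part (ii) of the theorem, with probability close to one, every eigenvector in the microscopic window has
nearly all of its mass on boundedly many coordinates. In particular, $\sum_j\psi_k(j)^4$ is bounded below.
Part (iii) says the same for all but a small fraction of the eigenvectors with eigenvalue in $I$.
\item The theorem covers all of $I_\alpha$, with no exceptional energies or values of $\alpha$. In view of the
delocalization result in \cite{ABL}, only the critical set $\{\lambda=1\}$ is left undecided.
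For $\alpha$ near $0$ or $1$, this set contains exactly one positive energy \cite{ABL}.
\item The proof uses that the entries are exactly stable. We do not treat general laws in the domain of
attraction of $X$.
\end{enumerate}
\end{remark}

For $n\le N$ let $H^{[n]}$ be the upper left $n\times n$ block of $H$, and let $e_j$ be the coordinate vectors.
Theorem~\ref{main} will be deduced from the following bounds on the Green's function.

\begin{theorem}\label{main2}
Let $E\to E_*\in I_\alpha$. There is $\gamma\in(0,\beta/4]$, depending only on $\alpha$ and $E_*$, with the
following property. Let $0<\ve\le\frac12$, $\eta=N^{-1+\ve}$, $n\in\{N-1,N\}$ and $G=(H^{[n]}-E-i\eta)^{-1}$.
Then, for all large $N$,
\[
\E\,\|Ge_1\|^\alpha\le C\;,\qquad \E\,\big(\eta\|G^2e_1\|\big)^\alpha\le CN^{-\gamma}\;.
\]
\end{theorem}

It is essential that $\gamma$ does not depend on $\ve$. The gain $N^{-\gamma}$ will pay for the passage from the
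scale $N^{-1+\ve}$ to the scale $N^{-1}$.

Proposition~\ref{main1} is proved in Section~\ref{sec-limit}. Section~\ref{sec-forms} collects estimates on
quadratic forms in stable variables. In Section~\ref{sec-fxp} we show that the finite matrix follows the solution
of \eqref{eq-fp} down to the scale $N^{-1+\ve}$. Section~\ref{sec-lin} treats the linearized equation, and
Section~\ref{sec-proofs} contains the proofs of Theorems~\ref{main2} and~\ref{main}.
Two elementary facts are proved in Appendix~\ref{app}.
Constants $C,c>0$ never depend on $N$, and $N$ is always assumed to be large.

\section{Proof of Proposition~\ref{main1}}\label{sec-limit}

For $x\in\overline\HH$ and $0<p<1$ we have
\begin{equation}\label{eq-cone}
\cos(\pi p/2)\,|x|^p\le\re(-ix)^p\;,
\end{equation}
and for $x\in\HH$ and $0<p\le1$,
\begin{equation}\label{eq-laplace}
(-ix)^{-p}=\frac1{\Gamma(p)}\int_0^\infty t^{p-1}e^{itx}\,dt\;.
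\end{equation}
The values of $y(z)$ lie in the cone $|\arg y|\le\pi\beta/2$. A non-zero point of this cone can be written as
$y=p_+e^{-i\pi\beta/2}+p_-e^{i\pi\beta/2}$ with $p_\pm\ge0$. Let $S_\pm$ be independent positive random variables
with Laplace transform $e^{-\kappa u^\beta}$, and put $\Sigma_y=p_+^{1/\beta}S_+-p_-^{1/\beta}S_-$.
Then $\E e^{it\Sigma_y}=e^{-\kappa t^\beta y}$ for $t>0$, and $\Sigma_y$ has a bounded density. Hence
\begin{equation}\label{eq-prob}
\varphi_p(z,y)=\E\big(-i(z+\Sigma_y)\big)^{-p}\qquad\text{for } z\in\overline\HH,\ 0<p<1\;.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{main1}]
By \eqref{eq-phi} we have $|\varphi_\beta(z,y)|\le C/\re y$, so \eqref{eq-fp} gives $|y(z)|\le C$.
The variables $\Sigma_{y(z)}$ are therefore tight. By \eqref{eq-cone} and \eqref{eq-prob}, $\re y(z)$ is bounded
away from zero on bounded sets of $z$.

Let $E\in\RR$. The set of limit points of $y(z)$ as $z\to E$ is compact and connected. It consists of zeros of
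$y\mapsto y-\varphi_\beta(E,y)$. This function is analytic for $\re y>0$ and is non-zero for large real $y$, so its
zeros are isolated. Thus there is only one limit point, and $y$ extends continuously. It follows that $\rho$,
$\ell$ and $\lambda$ are continuous and that $I_\alpha$ is open.

Put $\sigma=E+\Sigma_{y(E)}$. By \eqref{eq-fp} and \eqref{eq-prob}, $p_\pm=\E[|\sigma|^{-\beta};\mp\sigma>0]$.
If $p_+$ were zero, then $\sigma=E-p_-^{1/\beta}S_-$ would be negative with positive probability, a contradiction.
So $p_+>0$, and likewise $p_->0$. Therefore $\sigma$ has an everywhere positive density. By Fourier inversion,
$\rho(E)$ is the value of this density at $0$.

The density of $\Sigma_y$ at $x$ is at most $C/|x|$, uniformly in $y$, because this bound holds for $S_\pm$ and is
invariant under scaling. Hence $|\ell(E)|\le C\,\E|\sigma|^{-\alpha}\le C|E|^{-\alpha}$, and $\lambda(E)\to0$ as
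$|E|\to\infty$.
\end{proof}

From \eqref{eq-prob} we also record that
\begin{equation}\label{eq-argl}
\ell(E)\ne0\;,\qquad |\arg\ell(E)|\le\pi\beta\;.
\end{equation}

\section{Some estimates on quadratic forms}\label{sec-forms}

In this section $0<\ve\le\frac12$, $n\le N$, and $z=E+i\eta$ with $N^{-1+\ve}\le\eta\le1$.
The matrix $G$ is the resolvent at $z$ of a deterministic real symmetric $n\times n$ matrix.
Let $h_0,h_1,\ldots,h_n$ be independent copies of $N^{-1/\alpha}X$ and $h=(h_1,\ldots,h_n)^\top$.
We write $\langle u,v\rangle=\sum_ju_jv_j$, without complex conjugation.

We can represent $h_j=\sqrt{w_j}\,g_j$, where all variables are independent, the $g_j$ are standard Gaussian, and
$\E e^{-uw_j}=e^{-c_0u^\beta/N}$ for $\re u\ge0$. By \eqref{eq-X}, $c_0\,\E|g_j|^\alpha=\kappa$.
Expectation over the $g_j$ alone is denoted by $\E_g$. The Laplace transform and the tail of the positive stable
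law give, for $x,t>0$,
\begin{gather}
\E\min(1,xw_j)\le Cx^\beta/N\;,\qquad \PP(xw_j\le t)\le\exp\big(-c\,x^\beta t^{-\beta}/N\big)\;,\label{eq-w1}\\
\PP(w_j>N)\le CN^{-1-\beta}\;,\qquad \E[w_j^\beta;\,w_j\le N]\le CN^{-1}\log N\;.\label{eq-w2}
\end{gather}
For a matrix $B$ put $q_B:=\E_g\|Bh\|^2=\sum_jw_j\|Be_j\|^2$. By Jensen's inequality and \eqref{eq-w1},
\begin{equation}\label{eq-Bh}
\E\min(1,\|Bh\|^2)\le\E\min(1,q_B)\le\frac CN\sum_j\|Be_j\|^\alpha\;.
\end{equation}

For a symmetric matrix $M$ with $\im M\ge0$ define
\begin{equation}
Y(M):=\frac1N\sum_j(-iM_{jj})^\beta\;.
\end{equation}
By \eqref{eq-cone}, $|Y(M)|\le\frac1N\sum_j|M_{jj}|^\beta\le2\re Y(M)$.

\begin{defini}
Let $A\ge1$. A matrix $M$ is \emph{admissible}, with constant $A$, if $M=\re G+\tau\im G$ for some
$\tau\in\overline\HH$ with $|\tau|\le1$, and if $|Y(G)|\le A$ and $|Y(M)|\ge1/A$.
\end{defini}

The choice $\tau=i$ gives $M=G$. The constants in this section depend on $A$ and $\ve$, but not otherwise on $M$.
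For admissible $M$ we have $|M_{jj}|\le2|G_{jj}|$ and $M^*M\le2G^*G$. The identity $\|Ge_j\|^2=\im G_{jj}/\eta$
and Jensen's inequality then give
\begin{equation}\label{eq-ward}
\frac1N\sum_k|M_{jk}|^\alpha\le\Big(\frac2{N\eta}\,|G_{jj}|\Big)^\beta\le CN^{-\ve\beta}|G_{jj}|^\beta\;.
\end{equation}
Let $J:=\{j:|M_{jj}|^\beta\ge|G_{jj}|^\beta/(4A^2)\}$. If $M=G$, then $J$ contains every index.

\begin{lemma}\label{lem-decay}
Let $M$ be admissible and $j\in J$. There is a function $D$ of $(w_k)_{k\neq j}$, with $\E D^2\le C$, such that
for all $v\in\RR^n$ and $t>0$,
\[
\big|\E_g\,e^{it\langle h+v,M(h+v)\rangle}\big|\le C\,(1+tw_j|M_{jj}|)^{-1/2}\,(1+t/D)^{-3/2}\;.
\]
\end{lemma}

\begin{proof}
Give the index $k$ the mass $\pi_k=|M_{kk}|^\beta/N$. The total mass is at least $1/A$, and the complement of $J$
has mass at most $1/(2A)$. Call two indices $k,l$ \emph{close} if $100\,|M_{kl}|^2\ge|M_{kk}M_{ll}|$.
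By \eqref{eq-ward}, the indices close to a given $k\in J$, including $k$ itself, have total mass at most
$CN^{-\ve\beta}$. In particular, we can split $J$ into three sets $J_1,J_2,J_3$, each of mass at least $1/(8A)$.

Put $j_0=j$. For $l=1,2,3$ in turn, let $j_l$ maximize $w_k|M_{kk}|$ among those $k\in J_l$ which are not close to
any of $j_0,\ldots,j_{l-1}$. The set of candidates has mass at least $1/(10A)$, and it is independent of
$(w_k)_{k\in J_l}$. By \eqref{eq-w1},
\[
\PP\big(w_{j_l}|M_{j_lj_l}|\le t\big)\le\exp(-ct^{-\beta})\;.
\]
Hence $D:=\max_{l=1,2,3}(w_{j_l}|M_{j_lj_l}|)^{-1}$ satisfies $\E D^2\le C$.

Fix all $w_k$, and all $g_k$ with $k\notin S:=\{j_0,\ldots,j_3\}$. Since $\im M\ge0$, Lemma~\ref{lem-gauss}
bounds the modulus of the integral over the remaining four Gaussians by $|\det B|^{-1/2}$, where
\[
B_{kl}=\delta_{kl}-2it\sqrt{w_kw_l}\,M_{kl}\;,\qquad k,l\in S\;.
\]
As $\im M_{kk}\ge0$, we have $|B_{kk}|\ge\max(1,2tw_k|M_{kk}|)$. No two elements of $S$ are close, so
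$|B_{kl}|\le\frac1{10}|B_{kk}B_{ll}|^{1/2}$ for $k\ne l$. It follows that
$|\det B|\ge(7/10)^4\prod_{k\in S}|B_{kk}|$.
\end{proof}

\begin{lemma}\label{lem-diag}
For admissible $M$ and $t>0$,
\[
\big|\E\,e^{it\langle h,Mh\rangle}-e^{-\kappa t^\beta Y(M)}\big|\le C(1+t)N^{-\ve\beta/3}\;.
\]
The same holds if one coordinate of $h$ is replaced by zero.
\end{lemma}

\begin{proof}
Let $O=\sum_{j\ne k}h_jh_kM_{jk}$. Then $\E_g|O|^2=2\sum_{j\ne k}w_jw_k|M_{jk}|^2$. We discard the event that
some $w_k$ exceeds $N$, and use \eqref{eq-w1}, \eqref{eq-w2} and \eqref{eq-ward} to get
\[
\E\min(1,|O|^2)\le CN^{-\beta}+\frac{C\log N}{N^2}\sum_{j,k}|M_{jk}|^\alpha\le CN^{-\ve\beta}\log N\;.
\]
Both $\langle h,Mh\rangle$ and its diagonal part lie in $\overline\HH$. So dropping $O$ changes the expectation by
at most $(2+t)\,\E\min(1,|O|)$.

The diagonal part contributes the product over $j$ of
\[
\E e^{ith_j^2M_{jj}}=\E\exp\big(-c_0|g_j|^\alpha t^\beta(-iM_{jj})^\beta/N\big)\;.
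\]
This factor differs from $\exp(-\kappa t^\beta(-iM_{jj})^\beta/N)$ by at most $Ct^\alpha\pi_j^2$, and both have
modulus at most one. Since $\sum_j\pi_j\le C$ and $\pi_j\le C\eta^{-\beta}/N\le CN^{-1/2}$, the estimate follows.
Setting one coordinate to zero only removes a term of modulus $\pi_j$ from $Y(M)$.
\end{proof}

\begin{lemma}\label{lem-mom}
Let $M$ be admissible, $\zeta\in\HH$ and $L=\zeta-h_0+\langle h,Mh\rangle$. Uniformly in $\zeta$ we have:
\begin{enumerate}[{\rm (i)}]
\item $|\E(-iL)^{-p}-\varphi_p(\zeta,Y(M))|\le C_pN^{-c\ve}$ for $0<p\le1$.
\item $\E\im(-1/L)\le C$, and $\E|L|^{-p}\le C_p$ for $0<p<1$.
\item For every matrix $B$,
\[
\E\big[\im(-1/L)\,\min(1,\|Bh\|^2)\big]\le C\Big(\frac1N\sum_j\|Be_j\|^\alpha\Big)^{1/2}\;.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use \eqref{eq-laplace} and split the integral at $T=N^{\ve\beta/9}$. For $t\le T$, apply Lemma~\ref{lem-diag}
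and $|\E e^{-ith_0}-1|\le Ct^\alpha/N$. This gives an error $CT^2N^{-\ve\beta/3}$. For $t>T$,
Lemma~\ref{lem-decay} gives $|\E e^{itL}|\le C(1+t)^{-3/2}$, and $\re Y(M)\ge c$. So both tails are at most
$CT^{-1/2}$.

(ii) This follows from (i), \eqref{eq-cone} and $\im(-1/L)=\re(-iL)^{-1}$.

(iii) By \eqref{eq-laplace} and Lemma~\ref{lem-decay}, $\E_g\im(-1/L)\le CD$. This remains true if $h$ is shifted
by any real vector. It therefore remains true if $g$ is a centered Gaussian vector with any covariance
$\ge\one$, since such a vector is a standard one plus an independent shift.

Given $w$, write $\|Bh\|^2=\langle g,Qg\rangle$ with $Q\ge0$ real and of trace $q_B$. We may assume $q_B>0$.
The weight $\exp(\|Bh\|^2/(4q_B))$ has mean $\det(\one-Q/(2q_B))^{-1/2}\le\sqrt2$. After normalization it turns
$g$ into a centered Gaussian vector with covariance $(\one-Q/(2q_B))^{-1}\ge\one$. Using
$\|Bh\|^2\le4q_B\exp(\|Bh\|^2/(4q_B))$ we obtain
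\[
\E_g\big[\im(-1/L)\min(1,\|Bh\|^2)\big]\le CD\min(1,q_B)\;.
\]
The Cauchy--Schwarz inequality and \eqref{eq-Bh} complete the proof.
\end{proof}

\section{The fixed point equation for the finite matrix}\label{sec-fxp}

Let $G$ and $\hat G$ be the resolvents at $z$ of $H^{[n]}$ and $H^{[n+1]}$. We label the additional index by $0$,
its diagonal entry by $h_0$ and the rest of its row by $h$. Conditional expectation given $H^{[n]}$ is denoted by
$\E'$. We extend $G$ by zero to the additional index. The Schur complement formula gives
\begin{gather}
\hat G_{00}=-1/F(z)\;,\qquad F(z):=z-h_0+\langle h,(H^{[n]}-z)^{-1}h\rangle\;,\label{eq-schur}\\
\hat Ge_0=\hat G_{00}\,(e_0-Gh)\;,\qquad \hat G=G+\hat Ge_0\,(\hat Ge_0)^\top/\hat G_{00}\;.\label{eq-schur2}
\end{gather}
Consequently
\begin{equation}\label{eq-change}
\sum_j|\hat G_{jj}-G_{jj}|=\frac{\im\hat G_{00}}{\eta\,|\hat G_{00}|}\le\frac1\eta\;,\qquad
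|Y(\hat G)-Y(G)|\le C(N\eta)^{-\beta}\;.
\end{equation}
The second bound follows from the first, because $x\mapsto(-ix)^\beta$ is $\beta$-H\"older on $\overline\HH$.

\begin{prop}\label{prop-local}
Let $E\to E_*\in\RR$, $y_*=y(E_*)$ and $0<\ve\le\frac12$. There is a sequence $r_N\to0$ such that, for
$z=E+iN^{-1+\ve}$ and all $N-\sqrt N\le n\le N$,
\[
\PP\big(|Y(G)-y_*|>r_N\big)\le N^{-10}\;.
\]
\end{prop}

\begin{proof}
By a diagonal argument, it suffices to prove the bound for large $N$ with an arbitrarily small fixed $r$ in place
of $r_N$. We prove it for the matrix of size $n+1\le N$, where $n\ge N-2\sqrt N$.

\emph{Isolation.} As shown in Section~\ref{sec-limit}, $y_*$ is an isolated solution of $y=\varphi_\beta(E_*,y)$.
Take $r\le\frac1{10}\re y_*$ so small that there is no other solution with $|y-y_*|\le2r$. By continuity there are
$c_1>0$ and $\eta_0\in(0,1)$ such that $|y(E_*+i\eta_0)-y_*|\le r/2$ and
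\begin{equation}\label{eq-annulus}
|y-\varphi_\beta(z,y)|\ge c_1\qquad\text{if } r\le|y-y_*|\le2r\text{ and }|z-E_*|\le2\eta_0\;.
\end{equation}

\emph{The approximate equation.} Let $z=E+i\eta$ with $N^{-1+\ve}\le\eta\le\eta_0$. Let $\chi$ be a Lipschitz
function with values in $[0,1]$ which equals $1$ for $|y-y_*|\le2r$ and $0$ for $|y-y_*|\ge3r$. For an integer
$m\ge2$ put
\[
Z(y):=\chi(y)\,(y-\varphi_\beta(z,y))\;,\qquad \Psi:=\chi\,\overline Z\,|Z|^{2m-2}\;.
\]
The function $Z$ is bounded and Lipschitz, uniformly in $z$. Write $Y=Y(G)$ and $\hat Y=Y(\hat G)$.
Since the indices are exchangeable,
\begin{equation}\label{eq-stein}
\E|Z(\hat Y)|^{2m}=\E\Big[\Big(\frac{n+1}N(-i\hat G_{00})^\beta-\varphi_\beta(z,\hat Y)\Big)\Psi(\hat Y)\Big]\;.
\end{equation}
Let $\theta=N^{-c\ve}$ with $c$ small. By \eqref{eq-change}, $|\hat Y-Y|\le\theta$. Hence the integrand vanishes
outside the event $\{|Y-y_*|\le4r\}$, which depends only on $H^{[n]}$. On this event $G$ is admissible, with a
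fixed constant. Lemma~\ref{lem-mom} then gives
\[
\Big|\frac{n+1}N\,\E'(-i\hat G_{00})^\beta-\varphi_\beta(z,Y)\Big|\le\theta\;,\qquad
\E'|\hat G_{00}|^\beta\le C\;.
\]
Replacing $\hat Y$ by $Y$ in the integrand of \eqref{eq-stein} costs at most
\[
C\theta\,(1+|\hat G_{00}|^\beta)\,(|Z(Y)|+\theta)^{2m-2}\;.
\]
After this replacement we take $\E'$ and obtain
\[
\E|Z(\hat Y)|^{2m}\le C\theta\,\E(|Z(Y)|+\theta)^{2m-2}\le C\theta\,\E(|Z(\hat Y)|+\theta)^{2m-2}\;.
\]
By Young's inequality, $\E|Z(\hat Y)|^{2m}\le C_m\theta^m$. (Recursive moment bounds of this type are familiar from
Stein's method, cf.\ \cite{Cha}.) Taking $m$ large and using \eqref{eq-annulus},
\begin{equation}\label{eq-forbidden}
\PP\big(r\le|\hat Y-y_*|\le2r\big)\le N^{-20}\;.
\end{equation}

\emph{Continuity.} At $\eta=\eta_0$, the function $(-ix)^\beta$ is a uniform limit of Lipschitz functions $\phi$
on the bounded range of the $G_{jj}$. By \eqref{eq-change}, the average $\frac1N\sum_j\phi(G_{jj})$ changes by
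$O(1/N)$ if one row and column are removed or resampled. So removing $2\sqrt N$ indices has a negligible effect,
and Azuma's inequality applies. Together with the convergence in law of $(H-z)^{-1}_{11}$, this shows that
$|\hat Y-y_*|<r$ at $\eta=\eta_0$, outside an event of probability at most $Ce^{-cN}$.

Now apply \eqref{eq-forbidden} on a grid in $[N^{-1+\ve},\eta_0]$ of mesh about $N^{-3}$ which contains both end
points. Since $|\partial_\eta\hat Y|\le\eta^{-1-\beta}\le N^2$, the value of $\hat Y$ cannot jump across the
annulus between neighboring grid points. Hence $|\hat Y-y_*|<r$ on the whole grid, with probability at least
$1-N^{-10}$.
\end{proof}

\section{The linearized equation and its spectrum}\label{sec-lin}

The quantity $\|Ge_j\|^2=\im G_{jj}/\eta$ measures the response of the Green's function to a small imaginary part
of the energy. By \eqref{eq-schur2}, adding an index multiplies the column $Ge_j$ by $-h_j\hat G_{00}$.
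We will show that this step contracts on average, in a suitably weighted $s$-th moment.

For $\alpha<s\le1$ put $s_\pm=(s\pm\alpha)/2$, so that $0<s_-<\frac12$ and $s_-<s_+<1$. With $\ell=\ell(E_*)$
define
\begin{equation}\label{eq-T}
T_s:=\beta\,\Gamma(s_-)\Gamma(1-s_+)
\begin{pmatrix}\im(e^{i\pi\beta}\,\overline\ell)&\im(e^{i\pi s/2}\,\ell)\\[2pt]
\im(e^{i\pi s/2}\,\overline\ell)&\im(e^{i\pi\beta}\,\ell)\end{pmatrix}\;.
\end{equation}
By \eqref{eq-argl}, the diagonal entries are non-negative and the off-diagonal entries are positive.
Let $\lambda_s$ be the Perron--Frobenius eigenvalue and $(c_+,c_-)^\top$ a positive eigenvector.
The eigenvalue depends continuously on $s$. Comparison with \eqref{eq-lambda} shows that
\begin{equation}\label{eq-l1}
\lambda_1=\lambda(E_*)\;.
\end{equation}

For $0<|p|<1$ and $x=|x|e^{i\vartheta}$ with $0\le\vartheta\le\pi$, let
\[
f_p(x):=|x|^p\;\frac{c_+\sin(p(\pi-\vartheta))+c_-\sin(p\vartheta)}{\sin(p\pi)}\;.
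\]
This is the harmonic function which is homogeneous of degree $p$ and has $f_p(\pm1)=c_\pm$.
It is comparable to $|x|^p$. Moreover, $f_p(x)=R_p((-ix)^p)$ with the real linear map
\begin{equation}\label{eq-Rp}
R_p(v):=\frac{\im\big(e^{i\pi p/2}(c_+\overline v+c_-v)\big)}{\sin(p\pi)}\;.
\end{equation}
The ratio $\sin(p\vartheta)/\sin(p\pi)$ is even in $p$. It is non-decreasing in $p\in(0,1)$, because $t\cot t$
decreases on $(0,\pi)$. Hence the weight $f:=f_{-s_-}$ satisfies
\begin{equation}\label{eq-major}
|x|^sf(x)\le f_{s_+}(x)\;.
\end{equation}

From now on $E\to E_*$, $\eta=N^{-1+\ve}$ and $z=E+i\eta$.

\begin{lemma}\label{lem-contr}
Let $\alpha<s<1$. On the event $\{|Y(G)-y_*|\le r_N\}$ we have, for every index $j$ of $G$,
\[
\E'\big[\,|h_j\hat G_{00}|^s\,f(\hat G_{00})\,\big]\le\frac{\lambda_s+o(1)}N\;f(G_{jj})\;.
\]
The error $o(1)$ is deterministic and uniform in $j$ and $n$.
\end{lemma}

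\begin{proof}
On the given event $G$ is admissible. Write $x=G_{jj}$. By Lemma~\ref{lem-dens}, the density of $h_j$ at $\xi$ is
at most $\beta|\xi|^{-1-\alpha}/N$. By \eqref{eq-major}, $N$ times the left hand side is therefore at most
\begin{equation}\label{eq-step1}
\int_\RR\beta\,|\xi|^{2s_--1}\;\E'\big[f_{s_+}(\hat G_{00})\,\big|\,h_j=\xi\big]\,d\xi\;.
\end{equation}
Since $0<s_-<\frac12$, scaling shows that the measure $\beta|\xi|^{2s_--1}d\xi$ is a mixture of the centered
Gaussian laws of variance $w$, with mixing measure $C_s\,w^{s_--1}dw$. Also $-i\hat G_{00}=(-iF)^{-1}$, where
$F=F(z)$. By \eqref{eq-laplace} and \eqref{eq-Rp}, the integral \eqref{eq-step1} equals $R_{s_+}(W)$, where
\[
W=\frac{C_s}{\Gamma(s_+)}\int_0^\infty\!\!\int_0^\infty t^{s_+-1}\,w^{s_--1}\;
\E'\big[e^{itF}\,\big|\,w_j=w\big]\,dt\,dw\;.
\]
Substitute $w=u/|x|$, which extracts a factor $|x|^{-s_-}$. By Lemma~\ref{lem-decay}, the remaining integrand is
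bounded by
\[
C\,t^{s_+-1}u^{s_--1}(1+tu)^{-1/2}(1+t)^{-3/2}\;.
\]
This is integrable, since the $u$-integral gives $Ct^{\alpha-1}(1+t)^{-3/2}$.

Next fix $t$ and $u$. Let $h^\circ$ be $h$ with its $j$-th coordinate replaced by zero. Then
\[
F=z-h_0+h_j^2x+2h_j\langle Ge_j,h^\circ\rangle+\langle h^\circ,Gh^\circ\rangle\;,\qquad h_j=\sqrt{u/|x|}\;g_j\;.
\]
By \eqref{eq-Bh} and \eqref{eq-ward},
\[
\E'\min\big(1,|\langle Ge_j,h^\circ\rangle|^2/|x|\big)\le\frac CN\sum_k\frac{|G_{jk}|^\alpha}{|x|^\beta}
\le CN^{-\ve\beta}\;.
\]
Thus the cross term tends to zero in probability, uniformly in $j$, however large or small $|x|$ may be.
The sum of the other terms lies in $\HH$, as does $F$. Lemma~\ref{lem-diag} now yields
\[
\E'\big[e^{itF}\,\big|\,w_j=u/|x|\big]=\E_g\big[e^{itxg_j^2u/|x|}\big]\;e^{itE_*-\kappa t^\beta y_*}+o(1)\;.
\]
We use dominated convergence and undo the Gaussian mixture. Since
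\[
\int_\RR\beta|\xi|^{2s_--1}e^{it\xi^2x}\,d\xi=\beta\,\Gamma(s_-)\,t^{-s_-}(-ix)^{-s_-}
\]
and $s_+-s_-=\alpha$, the result is
\[
W=\Lambda\,(-ix)^{-s_-}+o(|x|^{-s_-})\;,\qquad \Lambda:=\frac{\pi\beta\,\Gamma(s_-)}{\Gamma(s_+)}\,\ell\;.
\]

The functions $R_{s_+}(\Lambda(-ix)^{-s_-})$ and $f(x)$ are both real linear in $(-ix)^{-s_-}$. Such a function is
determined by its values at $x=1$ and $x=-1$. By \eqref{eq-Rp} and $\Gamma(s_+)\Gamma(1-s_+)=\pi/\sin(\pi s_+)$,
these two values of the first function are the entries of $T_s(c_+,c_-)^\top=\lambda_s(c_+,c_-)^\top$.
Hence it equals $\lambda_sf(x)$. As $f(x)\ge c|x|^{-s_-}$, the error term is $o(f(x))$.
\end{proof}

\section{Proof of the main theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{main2}]
By \eqref{eq-l1} we can fix $s$ and $s'=s+2\delta$, with $\max(\alpha,\frac12)<s<s'<1$, such that
$\lambda_s<1$ and $\lambda_{s'}<1$. This choice does not depend on $\ve$. Put
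\[
U_j=\|Ge_j\|\;,\qquad V_j=\eta\|G^2e_j\|\le U_j\;,
\]
and define $\hat U_0,\hat V_0$ in the same way from $\hat G$. By \eqref{eq-schur2},
\[
\hat G^2e_0=-\hat G_{00}\,G^2h+\frac{(\hat G^2)_{00}}{\hat G_{00}}\,\hat Ge_0\;,
\]
and $|(\hat G^2)_{00}|\le\hat U_0^2$. Therefore
\begin{align}
\hat U_0&\le\sum_j|h_j\hat G_{00}|\,U_j+|\hat G_{00}|\;,\label{eq-recU}\\
\hat V_0&\le\sum_j|h_j\hat G_{00}|\,V_j+\hat U_0\cdot\frac{\eta\,\hat U_0^2}{|\hat G_{00}|}\;.\label{eq-recV}
\end{align}
The last fraction equals $\im\hat G_{00}/|\hat G_{00}|$, which is at most one. We also have the deterministic bound
\begin{equation}\label{eq-crude}
f(G_{11})\,U_1^s\le C|G_{11}|^{-s_-}(|G_{11}|/\eta)^{s/2}\le C\eta^{-s_+}\le CN\;.
\end{equation}

Let $u_n=\E[f(G_{11})U_1^s]$ and $v_n=\E[f(G_{11})V_1^s]$, where $n$ is the size of $G$. Fix
$\lambda'\in(\lambda_s,1)$. Raise \eqref{eq-recU} to the power $s$, use subadditivity, and multiply by
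$f(\hat G_{00})$. On $\{|Y(G)-y_*|\le r_N\}$ apply Lemma~\ref{lem-contr} to the sum and Lemma~\ref{lem-mom}~(ii),
with $p=s_+$, to the last term. On the complement use Proposition~\ref{prop-local} and \eqref{eq-crude}.
By exchangeability,
\[
u_{n+1}\le\lambda'u_n+C\qquad\text{for } N-\sqrt N\le n<N\;.
\]
Starting from \eqref{eq-crude}, we get $u_n\le C$ for $n\ge N-\frac12\sqrt N$. The same argument works for $s'$,
so that
\begin{equation}\label{eq-sprime}
\E\big[|G_{11}|^{-s_--\delta}\,U_1^{s+2\delta}\big]\le C\qquad\text{for } n\ge N-\tfrac12\sqrt N\;.
\end{equation}

The $s$-th power of the last term in \eqref{eq-recV} is at most
$\eta^\delta\,\hat U_0^{s+2\delta}\,|\hat G_{00}|^{-\delta}$, because $\delta\le s$.
The same steps, combined with \eqref{eq-sprime}, therefore give
\[
v_{n+1}\le\lambda'v_n+C\eta^\delta\qquad\text{for } N-\tfrac12\sqrt N\le n<N\;.
\]
Hence $v_n\le C\eta^\delta$ for $n\in\{N-1,N\}$.

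It remains to remove the weight. Proposition~\ref{prop-local} and $|G_{11}|\le1/\eta$ imply
$\E|G_{11}|^\beta\le C$. Since $s_-\alpha/(s-\alpha)=\beta$, H\"older's inequality gives
\[
\E V_1^\alpha\le\big(\E\,|G_{11}|^{-s_-}V_1^s\big)^{\alpha/s}\big(\E|G_{11}|^\beta\big)^{1-\alpha/s}
\le C\eta^{\delta\alpha}\le CN^{-\delta\beta}\;.
\]
In the same way $\E U_1^\alpha\le C$. The theorem holds with $\gamma=\delta\beta\le\beta/4$.
\end{proof}

We now pass to the scale $1/N$. Fix $\ve=\gamma/10$ and $n=N-1$. Write $H'=H^{[N-1]}$, so that $G=(H'-z)^{-1}$
and $\hat G=(H-z)^{-1}$. Let $x_k=N(\mu_k-E)$, let $x_k'$ be the eigenvalues of $H'$ rescaled in the same way, and
put $\Pi'=\sum_k\delta_{x_k'}$. For $u\in\HH$ let $\zeta=E+u/N$. By \eqref{eq-schur},
\begin{equation}\label{eq-specmeas}
-\frac1{F(\zeta)}=N\sum_k\frac{\psi_k(0)^2}{x_k-u}\;.
\end{equation}
We compare $F$ with the affine function which agrees with it at $z$ and $\overline z$,
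\[
L(\zeta):=\zeta-h_0+\langle h,M(\zeta)h\rangle\;,\qquad M(\zeta):=\re G+\frac{\zeta-E}\eta\,\im G\;.
\]
Its slope is $1/\omega$, where $\omega:=(1+\|Gh\|^2)^{-1}$. Its zero is real, and we write it as $E+\xi/N$. Thus
\begin{equation}\label{eq-atom}
-\frac1{L(\zeta)}=\frac{N\omega}{\xi-u}\;.
\end{equation}
Define the events
\[
\Ee:=\big\{\eta\|G^2h\|\le N^{-3\ve}\big\}\;,\quad
\Gg:=\Big\{|Y(G)-y_*|\le r_N\,,\ \frac1N\sum_j(\im G_{jj})^\beta\le\eta^{\beta/2}\Big\}\;.
\]
The event $\Gg$ depends only on $H'$.

\begin{lemma}\label{lem-micro}
The following statements hold uniformly for $u$ in compact subsets of $\HH$.
\begin{enumerate}[{\rm (i)}]
\item On $\Ee$ we have $F(\zeta)/L(\zeta)=1+O(N^{-\ve})$ and
\[
\sum_k\frac1{x_k-u}=\sum_k\frac1{x_k'-u}+\frac1{\xi-u}+O(N^{-\ve})\;.
\]
\item On $\Gg$ the matrix $M(\zeta)$ is admissible, with a fixed constant. Uniformly on $\Gg$,
\[
\E'\im(-1/L(\zeta))\to\pi\rho(E_*)\;,\qquad \E'\big[\,|1/F(\zeta)-1/L(\zeta)|\,;\,\Ee\,\big]\to0\;.
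\]
\item $\PP(\Ee\cap\Gg)\to1$ and $\E\big[\im(-1/F(\zeta))+\im(-1/L(\zeta))\,;\,(\Ee\cap\Gg)^c\big]\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For real $t$ we have $|t-z|\le|t-\zeta|+2\eta$, and hence
\begin{equation}\label{eq-compare}
|t-z|\le CN^\ve|t-\zeta|\;.
\end{equation}

(i) Let $\nu$ be the spectral measure of $H'$ for the vector $h$. A direct computation gives
\[
F(\zeta)-L(\zeta)=(\zeta-z)(\zeta-\overline z)\int\frac{d\nu(t)}{(t-\zeta)\,|t-z|^2}\;.
\]
By \eqref{eq-compare} and the Cauchy--Schwarz inequality, this is at most $CN^\ve\eta^2\|Gh\|\,\|G^2h\|$ in modulus.
On the other hand, $|L(\zeta)|\ge\im\zeta\,(1+\|Gh\|^2)\ge c\|Gh\|/N$. So
\[
|F(\zeta)/L(\zeta)-1|\le CN^{2\ve}\,\eta\|G^2h\|\;,
\]
which is the first claim. By Cauchy's estimate, $\partial_u\log(F/L)=O(N^{-\ve})$ on $\Ee$. The second claim
follows by taking the logarithmic derivative of $\det(H-\zeta)=-F(\zeta)\det(H'-\zeta)$.

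(ii) Here $\tau=uN^{-\ve}$, so $|M_{jj}-G_{jj}|\le2\im G_{jj}$. On $\Gg$ this gives
$|Y(M(\zeta))-y_*|\le r_N+C\eta^{\beta/2}$. Thus $M(\zeta)$ is admissible, and the first limit follows from
Lemma~\ref{lem-mom}~(i) with $p=1$. Since $|L(\zeta)|\ge c/N$, Lemma~\ref{lem-mom}~(ii) with $p=1-\ve/2$ gives
$\E'|L(\zeta)|^{-1}\le CN^{\ve/2}$. Together with (i), this proves the second limit.

(iii) We have $\E(\im G_{11})^\beta=\eta^\beta\,\E\|Ge_1\|^\alpha\le C\eta^\beta$. Hence
$\PP(\Gg^c)\le C\eta^{\beta/2}\le CN^{-\gamma}$. Put $B=N^{3\ve}\eta\,G^2$, so that $\Ee^c=\{\|Bh\|>1\}$.
By Theorem~\ref{main2},
\[
\E\,\frac1N\sum_j\|Be_j\|^\alpha\le CN^{3\ve-\gamma}=CN^{-7\ve}\;.
\]
With \eqref{eq-Bh} this shows $\PP(\Ee^c)\to0$.

The functions $-1/F$ and $-1/L$ are Stieltjes transforms of positive measures, and both equal $\hat G_{00}$ at $z$.
By \eqref{eq-compare}, their imaginary parts at $\zeta$ are at most $CN^\ve\im\hat G_{00}$.
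On $\{|Y(G)-y_*|\le r_N\}$ we apply Lemma~\ref{lem-mom}~(ii) and (iii) with $M=G$. On the complement we use
$|\hat G_{00}|\le N$ and Proposition~\ref{prop-local}. This gives
\[
\E\big[\im\hat G_{00}\,;\,(\Ee\cap\Gg)^c\big]\le N^{-9}+CN^{-\gamma}+CN^{-7\ve/2}\le CN^{-3\ve}\;,
\]
which outweighs the factor $N^\ve$.
\end{proof}

In words, whenever an index carries spectral weight near $E$, adding it creates one eigenvalue, at $\xi$, and does
not move the others. We now turn this into a differential equation for the Laplace functional, in the spirit of the
Chen--Stein method.

\begin{proof}[Proof of Theorem~\ref{main}]
(i) Write $\rho=\rho(E_*)$. Let $\phi(x)=\sum_lb_l\im(x-u_l)^{-1}$ be a finite sum with $b_l>0$ and $u_l\in\HH$,
and let $\zeta_l=E+u_l/N$. Put $\Pi(\phi)=\sum_k\phi(x_k)$ and
\[
\Phi_N(t):=\E\,e^{-t\Pi(\phi)}\;,\qquad 0\le t\le1\;.
\]
We have $\Pi(\phi)=\sum_lb_lN^{-1}\im\operatorname{Tr}(H-\zeta_l)^{-1}$. By exchangeability,
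\[
-\Phi_N'(t)=\sum_lb_l\;\E\big[\im(-1/F(\zeta_l))\,e^{-t\Pi(\phi)}\big]\;.
\]
Lemma~\ref{lem-micro} and \eqref{eq-atom} turn this into
\begin{equation}\label{eq-ode0}
-\Phi_N'(t)=\E\Big[e^{-t\Pi'(\phi)}\int\phi\,e^{-t\phi}\,d\varkappa\;;\;\Gg\Big]+o(1)\;,\qquad
\varkappa:=N\,\E'[\omega\,\delta_\xi]\;.
\end{equation}
All errors here and below are uniform in $t$.

By Lemma~\ref{lem-micro}~(ii), $\int\im(x-u)^{-1}d\varkappa\to\pi\rho$ for each $u\in\HH$, uniformly on $\Gg$.
By uniqueness of the Poisson representation, the measures $\varkappa/(1+x^2)$ converge weakly on the circle
$\RR\cup\{\infty\}$ to $\rho\,dx/(1+x^2)$. The function $(1+x^2)\phi e^{-t\phi}$ is continuous on this circle.
So the inner integral in \eqref{eq-ode0} converges to $\rho\int\phi e^{-t\phi}dx$, uniformly on $\Gg$.

Next, $\|Gh\|$ is tight by \eqref{eq-Bh} and Theorem~\ref{main2}. Hence, for every $K$,
\[
\PP(|\xi|\le K\,;\,\Gg)\le\PP(\omega<N^{-1/2})+N^{-1/2}\,\E[\varkappa([-K,K])\,;\,\Gg]\to0\;.
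\]
Thus $\phi(\xi)\to0$ in probability, and Lemma~\ref{lem-micro}~(i) shows that $\Pi(\phi)-\Pi'(\phi)\to0$ in
probability. Equation \eqref{eq-ode0} becomes
\[
-\Phi_N'(t)=\Big(\rho\int\phi\,e^{-t\phi}\,dx\Big)\,\Phi_N(t)+o(1)\;.
\]
Since $\Phi_N(0)=1$, we conclude that
\[
\E\,e^{-\Pi(\phi)}\to\exp\Big(-\rho\int(1-e^{-\phi})\,dx\Big)\;.
\]
This is the Laplace functional of the Poisson process. It follows that the variables $\Pi(\im(x-u)^{-1})$,
$u\in\HH$, converge jointly in law to those of the Poisson process. The functions $(1+x^2)\im(x-u)^{-1}$ span a
dense subspace of the continuous functions on the circle. Hence $\Pi$ converges in distribution.

(ii) By exchangeability, the expectation in question equals
\[
N\,\E\sum_{|x_k|\le K}\psi_k(0)^2\,\one\{\psi_k(0)^2<\delta\}\;.
\]
For $x\in\RR$ and $v>0$, equation \eqref{eq-specmeas} gives
\begin{equation}\label{eq-window}
N\sum_{|x_k-x|\le v}\psi_k(0)^2\le2v\,\im\big(-1/F(E+(x+iv)/N)\big)\;.
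\end{equation}
Fix a large $R$ and $v\in(0,1)$. We discard three contributions.

First, by \eqref{eq-window} and Lemma~\ref{lem-micro}~(iii), the event $(\Ee\cap\Gg)^c$ contributes $o(1)$.

Second, consider $\Ee\cap\Gg\cap\{\|Gh\|>R\}$. We use \eqref{eq-window} for the window $[-K,K]$ and replace $F$ by
$L$ by Lemma~\ref{lem-micro}~(ii). Lemma~\ref{lem-mom}~(iii) with $B=G/R$ and Theorem~\ref{main2} then bound the
contribution by $C_KR^{-\beta}+o(1)$.

Third, on $\Ee\cap\Gg$ consider those $x_k$ which lie within distance $v$ of some $x_l'$. The $x_l'$ are fixed
given $H'$, so we can apply \eqref{eq-window} around each of them and take $\E'$. By Lemma~\ref{lem-micro}~(ii),
the contribution is at most
\[
2v\,(\pi\rho+o(1))\;\E\,\Pi'([-K-1,K+1])\le C_Kv\;.
\]
The last step uses interlacing and the bound $\E\,\Pi([-K-1,K+1])\le C_K$. This bound follows from exchangeability,
\eqref{eq-window} and Lemma~\ref{lem-micro}.

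In the remaining case, $\Ee$ holds, $\|Gh\|\le R$, and $\mu_k$ has distance at least $v/N$ from the spectrum of
$H'$. The eigenvalue equation gives
\[
\psi_k(0)^{-2}=1+\|(H'-\mu_k)^{-1}h\|^2\;.
\]
For $t$ in the spectrum of $H'$ we have $|t-z|\le3v^{-1}N^\ve|t-\mu_k|$. By the resolvent identity,
\[
\|(H'-\mu_k)^{-1}h-Gh\|\le2\eta\,\|(H'-\mu_k)^{-1}Gh\|\le6v^{-1}N^\ve\,\eta\|G^2h\|\le1\;.
\]
So $\psi_k(0)^2\ge(1+(R+1)^2)^{-1}$, and this case does not contribute if $\delta$ is smaller than that number.
For such $\delta$ the upper limit in (ii) is at most $C_K(R^{-\beta}+v)$. Now let $R\to\infty$ and $v\to0$.

(iii) Part (ii) holds for every convergent sequence of energies in $I$, and $\mathsf t_\delta$ is monotone in
$\delta$. By compactness, (ii) with $K=1$ therefore holds with a supremum over $E\in I$ inside the upper limit.
Covering $I$ by $O(N)$ windows $[E-1/N,E+1/N]$ with $E\in I$ finishes the proof.
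\end{proof}

\appendix

\section{A Gaussian integral and the stable density}\label{app}

\begin{lemma}\label{lem-gauss}
Let $q$ be a complex quadratic polynomial on $\RR^m$ with quadratic part $\langle x,Bx\rangle$, where $B$ is
symmetric and $\re B>0$. If $\re q\ge0$ on $\RR^m$, then
\[
\Big|(2\pi)^{-m/2}\int_{\RR^m}e^{-q(x)/2}\,dx\Big|\le|\det B|^{-1/2}\;.
\]
\end{lemma}

\begin{proof}
The left hand side equals $|\det B|^{-1/2}e^{-\re q(x_c)/2}$, where $x_c=x_1+ix_2\in\CC^m$ is the critical point
of $q$. Expanding around it gives $q(x_1)=q(x_c)-\langle x_2,Bx_2\rangle$. Hence $\re q(x_c)\ge\re q(x_1)\ge0$.
\end{proof}

\begin{lemma}\label{lem-dens}
For $0<\alpha<1$, the density $p$ of $X$ satisfies $p(x)\le\beta|x|^{-1-\alpha}$.
\end{lemma}

\begin{proof}
Let $x>0$. In the formula $\pi p(x)=\re\int_0^\infty e^{-itx-c_\alpha t^\alpha}dt$ we rotate the contour to
$t=-iu$. This gives
\[
p(x)=\frac1\pi\int_0^\infty e^{-ux-c_\alpha u^\alpha\cos(\pi\beta)}\,
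\sin\big(c_\alpha u^\alpha\sin(\pi\beta)\big)\,du
\le\frac{c_\alpha\sin(\pi\beta)\,\Gamma(1+\alpha)}{\pi\,x^{1+\alpha}}\;.
\]
By \eqref{eq-X}, the right hand side is $\beta x^{-1-\alpha}$.
\end{proof}

\end{document}
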